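\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\bcs}{\mathbin{\natural}}

\title[Exotic manifolds with trivial wrapped Fukaya category]{Infinitely many exotic symplectic manifolds with trivial wrapped Fukaya category.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 3$ we construct infinitely many pairwise non-symplectomorphic Weinstein structures of finite type on $\RR^{2n}$, all with vanishing symplectic cohomology and wrapped Fukaya category. The same holds in the almost symplectic class of every Weinstein domain of dimension at least six whose first Chern class vanishes on spheres. The examples are told apart by the symplectic cohomology of \emph{other} fillings of their contact boundaries.
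\end{abstract}

\maketitle

\section{Introduction.}

We study Weinstein domains on which Floer theory is trivial. Call a Weinstein domain \emph{empty} if its wrapped Fukaya category over $\ZZ$, or equivalently its symplectic cohomology over $\ZZ$, is zero.

Maydanskiy \cite{Ma} found an empty structure on $T^*S^n$ with an $(n-1)$-handle attached, for odd $n\geq3$. This was extended to $T^*S^n$ itself by Maydanskiy and Seidel \cite{MaS}, and to general Lefschetz fibrations by Abouzaid and Seidel \cite{AS2}. It is now known that every Weinstein domain of dimension at least six has an empty counterpart, its flexible version \cite{CE,MuS}. There remains the problem, raised at the end of \cite{Ma}, of telling empty domains apart. Harris \cite{H} distinguished arbitrarily large finite families of them in dimension six. Murphy and Siegel \cite{MuS,Si} found empty domains which are not flexible in every even dimension from six on. These arguments deform the symplectic form or the Floer theory by a cohomology class of positive degree, so they do not apply to contractible domains. The exotic Euclidean spaces of \cite{SS,Mc,AS2} are all detected by non-vanishing of symplectic cohomology. To our knowledge it has been open whether an empty Weinstein structure on $\RR^{2n}$ must be standard. Our main result is as follows.

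\begin{thm}\label{main}
Let $W$ be a connected Weinstein domain of dimension $2n\geq6$ such that $c_1(W)$ vanishes on $\pi_2(W)$. There is an infinite family of Weinstein domains $W_N$ such that:
\begin{itemize}
\item Each $W_N$ is diffeomorphic to $W$, by a diffeomorphism matching the homotopy classes of almost complex structures.
\item Each $W_N$ is empty, and so contains no closed exact Lagrangian submanifold.
\item For $N'\neq N$ there is no symplectic embedding of $W_{N'}$ into the completion of $W_N$.
\item No $W_N$ embeds symplectically into the completion of a $2n$-dimensional flexible domain whose first Chern class vanishes on $\pi_2$.
\end{itemize}
\end{thm}

So the completions are pairwise non-symplectomorphic, and none is flexible. The theorem applies to the manifolds of \cite{Ma}, to cotangent bundles, and to the ball. The range of dimensions is optimal, since the Weinstein structure on the four-ball is unique up to deformation equivalence \cite[Chapter 16]{CE}. We have not been able to remove the hypothesis on $c_1$.

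The geometric part of the proof is a statement of independent interest.

\begin{thm}\label{twin}
Let $B$ be a Weinstein domain diffeomorphic to the ball $D^{2n}$, with $n\geq3$. There are Weinstein domains $X$ and $X'$, both diffeomorphic to $D^{2n}$, such that:
\begin{itemize}
\item $\partial X$ and $\partial X'$ are contactomorphic.
\item $X$ is empty.
\item $B$ is a Weinstein subdomain of $X'$, and $X'$ is a Weinstein subdomain of a boundary connected sum $B\bcs Q_0$, where $Q_0$ is flexible and homotopy equivalent to $S^n$.
\end{itemize}
\end{thm}

If $B$ is not empty then neither is $X'$. Thus vanishing of symplectic cohomology is not determined by the contact boundary, even among contractible fillings. Wherever $X$ embeds, we can cut it out and insert $X'$, and Floer theory then obstructs the embedding.

We obtain $X$ and $X'$ by removing two Lagrangian discs with the same boundary from one domain. Removal of Lagrangian discs is used in \cite{CET,LS}. Our discs come from a higher-dimensional variant of the three-component links of Piccirillo \cite{P}, which Casals, Etnyre and Kegel \cite{CEK} adapted to contact three-manifolds. To get infinitely many examples we use the degrees of invertible elements of symplectic cohomology. The idea that a circle action makes Floer cohomology periodic is Seidel's \cite{Se1,Se2}. Our comparison of fillings adapts the neck-stretching arguments of \cite{BO,CFO,L1,Ue,Z} to a situation in which some Reeb orbits have negative degree.

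Section 2 collects what we need about Weinstein handles. Section 3 constructs $X$, $X'$ and $W_N$. Section 4 recalls the relevant Floer theory, and Section 5 uses it to prove both theorems. Section 6 gives one further consequence and says what is left open.

\section{Liouville domains and Weinstein handles.}

Our reference is \cite{CE}. Unless stated otherwise, domains have dimension $2n\geq6$. The completion of a Liouville domain $(Z,\lambda)$ is $\hat Z$. It contains the symplectization of $\partial Z$, on which $\lambda=r\alpha$ with $\alpha=\lambda|_{\partial Z}$.

\begin{dfn}
A \emph{ball} is a Weinstein domain diffeomorphic to $D^{2n}$. For Weinstein domains, $Z\subset Z'$ means that up to Weinstein homotopy $Z'$ is obtained from $Z$ by attaching handles. For Liouville domains, $Z\prec Z'$ means that there is an embedding $i\colon Z\to\hat Z'$ with $i^*\lambda'-\lambda$ exact.
\end{dfn}

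The relation $\prec$ is transitive, is invariant under deformation, and is implied by $\subset$. The relation $\subset$ is preserved by boundary connected sum. A Weinstein domain has the same fundamental group as its boundary, so a contractible one is a ball by the h-cobordism theorem.

Legendrian spheres are parametrized, up to the action of $O(n)$. We write $h_\Lambda$ for the $n$-handle attached along $\Lambda$. Its \emph{core} is the whole stable manifold of its critical point. We use the following facts.

\begin{itemize}
\item[(W1)] The Liouville flow identifies the complement of $\Lambda$ in $\partial Z$ with the complement of the belt sphere in $\partial(Z\cup h_\Lambda)$. Handles along disjoint spheres can be attached in any order. Contact $(+1)$-surgery on the belt sphere gives back $\partial Z$. See \cite{CE,CM}.
\item[(W2)] Every formal Legendrian embedding is formally isotopic to a loose one, and formally isotopic loose Legendrians are Legendrian isotopic. A stabilization, obtained by pushing one of the two sheets at a cusp edge of the front through the other, is loose. See \cite{Mu} and \cite[Chapter 7]{CE}.
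\item[(W3)] A domain is \emph{flexible} if, up to Weinstein homotopy, it is obtained from a subcritical one by attaching $n$-handles along a loose link. Every Weinstein domain $W$ carries a flexible structure $W_{\mathrm{flex}}$ with the same homotopy class of almost complex structures \cite{CE}.
\item[(W4)] Every ball is Weinstein homotopic to one with exactly three handles, of indices $0$, $n-1$ and $n$ \cite{L2}.
\end{itemize}

\begin{lem}\label{replace}
Let $X$ and $X'$ be balls with contactomorphic boundaries. Suppose that $X$ embeds symplectically in $\hat A$, where $A$ is a simply connected Liouville domain with $c_1=0$. Then there is a simply connected Liouville domain $A'$ with $c_1=0$ such that $X'\prec A'$ and $\partial A'$ is contactomorphic to $\partial A$.
\end{lem}

\begin{proof}
The embedding is exact because $H^1(X)=0$. After changing the Liouville form of $\hat A$ by the differential of a compactly supported function, we may assume that the embedding preserves Liouville forms. The contact form of $\partial X$ is induced on a hypersurface in $\hat X'$ transverse to the Liouville flow. Cut out $X$ and glue in the domain bounded by this hypersurface. Removing or inserting a ball affects neither $\pi_1$ nor $H^2$.
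\end{proof}

\begin{lem}\label{loosehandle}
If $B$ is a ball and $\Lambda\subset\partial B$ is a loose sphere, then $B\cup h_\Lambda$ is Weinstein homotopic to $B\bcs Q_0$, where $Q_0=D^{2n}\cup h$ is flexible. The homotopy carries the cocore of $h_\Lambda$ to that of $h$.
\end{lem}

\begin{proof}
As $\partial B$ is a sphere, $\Lambda$ is formally isotopic into a Darboux ball. By (W2) it is Legendrian isotopic to a sphere which lies in that ball and is loose there.
\end{proof}

\begin{dfn}
A submanifold $\Gamma$ of a contact manifold is a \emph{push-off annulus from $\Lambda_0$ to $\Lambda$} if it has a neighborhood modeled on that of $\{p=0,\ 0\leq z\leq1\}$ in $(J^1S^{n-1},dz-p\,dq)$, with the parametrized spheres $\Lambda_0$ and $\Lambda$ at $z=0$ and $z=1$. The spheres on which $z$ is constant are its \emph{leaves}.
\end{dfn}

\begin{lem}\label{carve}
Let $Z_0$ be a Weinstein domain and $\Gamma\subset\partial Z_0$ a push-off annulus from $\Lambda_0$ to $\Lambda$. Let $\Theta$ be a link of Legendrian spheres which is transverse to $\Gamma$ and disjoint from $\partial\Gamma$. Then $Z=Z_0\cup h_\Lambda\cup h_\Theta$ is Weinstein homotopic to a domain $X\cup h$, where $h$ is an $n$-handle and:
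\begin{enumerate}
\item $X=Z_0\cup h_{\Theta'}$, for a link $\Theta'$ containing every component of $\Theta$ which misses $\Gamma$.
\item $\partial X$ is the result of contact $(+1)$-surgery on $\Lambda_0\subset\partial Z$.
\item The cocore of $h$ deforms, along the homotopy, to a Lagrangian disc $D\subset Z\setminus Z_0$ transverse to the cores. It meets the core of $h_\Lambda$ once. It meets the core of the handle along a component $K$ of $\Theta$ in points corresponding to those of $K\cap\Gamma$, with the same signs up to one overall sign.
\end{enumerate}
\end{lem}

\begin{proof}
Put $Z_1=Z_0\cup h_\Lambda$. In the standard handle the Liouville flow is $(x,y)\mapsto(e^{-t}x,e^{2t}y)$. It carries the push-offs $\{|x|=1,\ y=zx\}$ of the attaching sphere, for $z<0$, to the push-offs $\{|y|=1,\ x=-\sqrt{|z|}\,y\}$ of the belt sphere. So in $\partial Z_1$ we can regard $\Gamma$ as a push-off annulus from $\Lambda_0$ to the belt sphere. Choose a contact isotopy $\psi_t$ of $\partial Z_1$, supported near $\Gamma$, which moves $\Lambda_0$ through the leaves onto the belt sphere.

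Let $Z^t$ be obtained from $Z_1$ by adding a collar and then attaching handles along $\psi_t(\Theta)$. This is a Weinstein homotopy starting at $Z$. In the collar, the product of $S^{n-1}$ with any curve in the $(r,z)$-plane is Lagrangian. Using the graph of a monotone function $z(r)$, extend the cocore of $h_\Lambda$ to a Lagrangian disc $D^t$ with boundary $\psi_t(\Lambda_0)$. This boundary misses $\psi_t(\Theta)$, so we get a family of discs $D^t\subset Z^t$ with Legendrian boundary.

The disc $D=D^0$ satisfies (3), because in the collar the cores are the cylinders over $\Theta$. The disc $D^1$ is the cocore itself. The link $\Theta'=\psi_1(\Theta)$ misses the belt sphere, so in $Z^1$ we can attach $h=h_\Lambda$ last, which gives (1). Finally, $\psi_1$ induces a contactomorphism $\partial Z\to\partial Z^1$ taking $\Lambda_0$ to the belt sphere of $h$. Now (2) follows from (W1).
\end{proof}

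\section{The construction.}

\subsection{Constructing $X$ and $X'$.}\label{sectwin}

Let $B$ be a ball. By (W4) we can write $B=S\cup h_K$, where $S$ consists of a $0$-handle and an $(n-1)$-handle.

Let $T$ be the standard ball with a standard $(n-1)$-handle attached, and let $\Lambda_1\subset\partial T$ be the Legendrian sphere which cancels that handle. In the front projection to $\RR^{n-1}\times\RR$, the handle is attached along the boundary of the flat disc $D^{n-1}\times\{0\}$. The sphere $\Lambda_1$ consists of this flat disc and a disc running over the handle.

Identify a neighborhood of $\Lambda_1$ with a neighborhood of the zero section in $J^1S^{n-1}$. Fix a small $\epsilon>0$. Choose a $C^1$-small Morse function $g>-\epsilon$ on $S^{n-1}$, with $0$ as a regular value, such that
\[
\Delta=\{g\leq0\}\cong S^1\times D^{n-2}
\]
lies in the interior of the flat disc. Put $\Lambda_0=j^1(-\epsilon)$ and $\Lambda_2=j^1g$. The three spheres $\Lambda_0,\Lambda_1,\Lambda_2$ are disjoint. The sets
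\[
\Gamma_1=\bigcup_{0\leq s\leq1}j^1(-\epsilon+s\epsilon),\qquad
\Gamma_2=\bigcup_{0\leq s\leq1}j^1\bigl(-\epsilon+s(g+\epsilon)\bigr)
\]
are push-off annuli from $\Lambda_0$ to $\Lambda_1$ and to $\Lambda_2$. For $\Gamma_2$ this is seen from the contactomorphism $j^1u\mapsto j^1\frac{u+\epsilon}{g+\epsilon}$. The intersections $\Lambda_2\cap\Gamma_1$ and $\Lambda_1\cap\Gamma_2$ are transverse. They correspond to the critical points of $g$ inside and outside $\Delta$, respectively. In particular
\begin{equation}\label{euler}
\Lambda_2\cdot\Gamma_1=\pm\chi(\Delta)=0 .
\end{equation}
We abbreviate $h_{\Lambda_i}$ to $h_i$.

\begin{lem}\label{loose}
The sphere $\Lambda_2$ is loose in $\partial(T\cup h_1)$.
\end{lem}

\begin{proof}
We use the front descriptions of handle slides and cancellations in \cite[Section 2]{CM}. After an isotopy of $\Lambda_2$ in the complement of $\Lambda_1$, the function $g$ is a positive constant over the $(n-1)$-handle. Slide $\Lambda_2$ over $h_1$ at a point of this region. This joins $\Lambda_2$ to a small Reeb push-off of $\Lambda_1$, along a sphere of cusps surrounding a hole. Enlarge the hole until the new sphere no longer passes over the $(n-1)$-handle. That handle can now be cancelled against $h_1$, which erases both from the diagram.

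The remaining front has two sheets, joined along a cusp edge near $\partial D^{n-1}$. One sheet is flat, at a height close to $0$, and the other is the graph of $g$. This is the Legendrian unknot with its upper sheet pushed through its lower sheet over a copy of $\Delta$. It is loose by (W2).
\end{proof}

We now form $S\bcs T$ and hook $K$ around $\Lambda_2$.

\begin{lem}\label{hook}
After a Legendrian isotopy of $K$ in $\partial(S\bcs T)\setminus\Gamma_1$ and a small change of $g$, the sphere $K$ meets $\Gamma_2$ transversally in exactly one point, which is interior, and $\Lambda_2$ is loose in $\partial\bigl((S\bcs T)\cup h_1\bigr)\setminus K$.
\end{lem}

\begin{proof}
By Lemma \ref{loose} there is a closed ball $O$ in $\partial((S\bcs T)\cup h_1)$ whose interior contains a loose chart for $\Lambda_2$. We may assume that $O$ misses $K$ and does not contain all of $\Lambda_2$. Extend $\Gamma_2$ by adding the leaves with $1<s<1+\eta$. For small $\eta$ each new leaf has a loose chart in $O$, and its defining function satisfies the conditions imposed on $g$.

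The annuli $\Gamma_i$ have codimension $n-1\geq2$. So the complement of $O\cup\Gamma_1\cup\Gamma_2$ is connected, and it contains $K$ as well as points of the extension. By a contact isotopy supported in this complement, make $K$ meet the extension. We can arrange that the intersections are transverse, finite in number, and on distinct leaves. Replace $\Lambda_2$ by a leaf just beyond the first of them.
\end{proof}

With these choices put
\[
Z^-=(S\bcs T)\cup h_K\cup h_1,\qquad Z=Z^-\cup h_2 .
\]
The isotopy of $K$ avoided $\Lambda_1$, so $Z^-$ is Weinstein homotopic to $B\bcs(T\cup h_1)$, and hence to $B$. By Lemmas \ref{hook} and \ref{loosehandle}, $Z$ is Weinstein homotopic to $B\bcs Q_0$.

Apply Lemma \ref{carve} to $Z$ in two ways, both with $Z_0=S\bcs T$.
\begin{itemize}
\item With $\Gamma=\Gamma_1$ and $\Theta=K\cup\Lambda_2$ we get a domain $X'$ and a disc $D'$.
\item With $\Gamma=\Gamma_2$ and $\Theta=K\cup\Lambda_1$ we get a domain $X$ and a disc $D$.
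\end{itemize}
Both $\partial X$ and $\partial X'$ are the result of $(+1)$-surgery on $\Lambda_0\subset\partial Z$, so they are contactomorphic. Since $K$ misses $\Gamma_1$, part (1) of the lemma gives
\begin{equation}\label{sandwich}
B\subset X'\subset B\bcs Q_0 .
\end{equation}

\subsection{$X$ and $X'$ are balls.}

\begin{prop}\label{balls}
The domains $X$ and $X'$ are diffeomorphic to $D^{2n}$.
\end{prop}

\begin{proof}
Both are obtained from $S\bcs T\simeq S^{n-1}\vee S^{n-1}$ by attaching $n$-handles. So it suffices to show that $H_{n-1}$ and $H_n$ vanish. We have $H_{n-1}(Z)=0$, and $H_n(Z)\cong\ZZ$ is generated by the difference of the cores of $h_1$ and $h_2$. The sequence of the pair $(Z,X')$ reads
\[
0\to H_n(X')\to H_n(Z)\xrightarrow{\ \cdot D'\ }\ZZ\to H_{n-1}(X')\to0 .
\]
By Lemma \ref{carve}(3) and \eqref{euler}, the middle map is an isomorphism. Hence $X'$ is a ball.

It follows that $\partial X$ is a sphere. The map $H_{n-1}(\partial X)\to H_{n-1}(X)$ is onto because $X$ is Weinstein, so $H_{n-1}(X)=0$. In the corresponding sequence for $X$, the middle map $\ZZ\to\ZZ$ is therefore onto. It is then injective, and $H_n(X)=0$.
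\end{proof}

\subsection{Constructing $W_N$.}\label{secBN}

We need a suitable family of balls $B$. Like McLean \cite{Mc}, we start from the complement of a Brieskorn hypersurface. Let $m=n-1\geq2$, let $q_1,\dots,q_m$ be the first $m$ primes, and put
\[
f=z_1^{q_1}+\dots+z_m^{q_m},\qquad d=q_1\cdots q_m,\qquad w=\sum_i d/q_i .
\]
Then $d>n$, and $w$ is prime to $d$. By Dirichlet's theorem, the set $\cN$ of primes $N>d$ with $N\equiv w \pmod d$ is infinite. Fix $N=w+kd\in\cN$.

Let $F=f^{-1}(1)$. The map
\begin{equation}\label{cover}
F\times\CC^*\to\CC^m\setminus f^{-1}(0),\qquad (z,s)\mapsto(s^{d/q_1}z_1,\dots,s^{d/q_m}z_m)
\end{equation}
is a cyclic cover of degree $d$. The plurisubharmonic function $|z|^2+(\log|s|)^2$ descends and has compact critical set. After a Morse perturbation, a large sublevel set downstairs is a Weinstein domain $M_0$ of dimension $2m$. We trivialize its canonical bundle by $\Omega=f^k\,dz_1\wedge\dots\wedge dz_m$. Up to a constant, $\Omega$ pulls back under \eqref{cover} to
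\begin{equation}\label{volume}
\Omega_F\wedge s^N\frac{ds}{s},\qquad\text{where }\ \Omega_F=\frac{dz_1\wedge\dots\wedge dz_m}{df}.
\end{equation}

The eigenvalues of the monodromy of $f$ are the products $\zeta_1\cdots\zeta_m$ with $\zeta_i^{q_i}=1\neq\zeta_i$. So its characteristic polynomial is the $d$-th cyclotomic polynomial. This takes the value $1$ at $1$, since $d$ is not a prime power. By the Wang sequence, $M_0$ has the homology of a circle. Its fundamental group is normally generated by a meridian of the irreducible hypersurface $f^{-1}(0)$.

Attach a $2$-handle along a meridian, in such a way that the trivialization $\Omega$ extends. The result is a contractible Weinstein domain $M_1$. Attach a second $2$-handle along a contractible circle to get $M_2\simeq S^2$, in such a way that $c_1(M_2)=Ne$ for a generator $e$ of $H^2(M_2)$. Both requirements can be met by the choice of framing if $m\geq3$, and of rotation number if $m=2$. Let $\lambda_M$ and $\phi\colon M_2\to[0,1]$ be the Liouville form and Morse function, with $\partial M_2=\phi^{-1}(1)$ and with $M_1$ a sublevel set.

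Let $E\to M_2$ be the principal $\RR/\ZZ$-bundle with Euler class $e$, so that $E\simeq S^3$. Choose a connection $\theta$ whose curvature $\sigma$ vanishes on $M_1$ and near the last critical point. On $E\times\RR$, with second coordinate $p$, put
\[
\lambda_R=R\lambda_M+p\,\theta,\qquad \Phi=p^2+\phi,\qquad P_N=\{\Phi\leq1\}.
\]
For large $R$ the form $d\lambda_R=(R\,d\lambda_M+p\sigma)+dp\wedge\theta$ is symplectic on $P_N$. Its Liouville field is the sum of $p\partial_p$ and a horizontal field. As $R\to\infty$ the latter converges to the Liouville field of $M_2$, with which it agrees near the critical points. So $P_N$ is a Liouville domain, and its Liouville field is gradient-like for the Morse--Bott function $\Phi$. Its deformation class does not depend on $R$.

Perturbing each critical circle into two critical points makes $P_N$ a Weinstein domain
\[
P_N=U\cup(\text{$2$-handle})\cup(\text{$3$-handle}),\qquad \hat U=\hat M_1\times T^*S^1 .
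\]
Let $B_N\subset P_N$ be the union of $U\simeq S^1$ and the $2$-handle. It is simply connected because $P_N$ is. Hence it is contractible, and so is a ball.

The canonical bundle of $P_N$ is equivariantly the pull-back of that of $M_2$. So it has a trivialization on which the circle acts with weight $\pm N$. This is its only trivialization up to homotopy. On $U$, identifying $T^*S^1$ with $\CC^*\ni t$, it is homotopic to $\Omega\wedge t^{\pm N}dt/t$.

\begin{dfn}
For $N\in\cN$, let $X_N$ and $X_N'$ be the balls obtained from $B=B_N$ in Section \ref{sectwin}. Put $W_N=W_{\mathrm{flex}}\bcs X_N$.
\end{dfn}

Since $X_N$ is a ball, $W_N$ has the first property in Theorem \ref{main}.

\section{Wrapped Fukaya category and symplectic cohomology.}

\subsection{The wrapped Fukaya category.}

Let $\cW(Z)$ denote the category of twisted complexes over the wrapped Fukaya category of a Weinstein domain $Z$, with integer coefficients. It is invariant under deformation. We use the following results.

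\begin{itemize}
\item[(F1)] The cocores of the $n$-handles generate $\cW(Z)$. More precisely, suppose that a Lagrangian disc with Legendrian boundary meets the skeleton only in the cores of $n$-handles, and does so transversally. Then it is an iterated cone of shifted cocores, one for each intersection point. See \cite{CDGG,GPS} and \cite{L3}.
\item[(F2)] If $h$ is an $n$-handle with cocore $C$, Viterbo restriction identifies $\cW(Z\cup h)/C$ with $\cW(Z)$. It takes the other cocores to themselves \cite{GPS}.
\item[(F3)] $\cW(Z\bcs Z')$ is the direct sum of $\cW(Z)$ and $\cW(Z')$, compatibly with cocores \cite{GPS}.
\item[(F4)] $\cW(Z)=0$ if and only if $SH^*(Z;\ZZ)=0$ \cite{Ga,CDGG}. Flexible domains are empty \cite{MuS}. Empty domains contain no closed exact Lagrangians \cite{V}.
\end{itemize}

\subsection{Symplectic cohomology.}

From now on symplectic cohomology has coefficients in $\ZZ/2$. It is graded by a trivialization of the canonical bundle, with the unit in degree $0$. It is a commutative ring, and $Z\prec A$ gives a graded unital ring homomorphism $SH^*(A)\to SH^*(Z)$, for the induced trivialization \cite{V,CO}.

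For $b>0$ not the period of a closed Reeb orbit, $SH^*_{<b}(A)$ is the Floer cohomology of a Hamiltonian of slope $b$. The relative group for slopes $b<c$ is $SH^*_{(b,c)}(A)$. The product maps $SH_{<b}\otimes SH_{<c}$ to $SH_{<b+c}$. Restriction to a subdomain with the same Liouville form respects all of this. We write $\eta$ for a sufficiently small positive number, in particular smaller than all periods, so that $SH^*_{<\eta}(A)=H^*(A)$.

The \emph{degree} of a nondegenerate Reeb orbit is $|\gamma|=\mu_{CZ}(\gamma)+n-3$. The orbit contributes generators of cohomological degrees $2n-3-|\gamma|$ and $2n-4-|\gamma|$. We need two results on Reeb orbits.

\begin{itemize}
\item[(S1)] Let $Q$ be flexible and simply connected, with $c_1=0$. For every $b$ one can push $\partial Q$ inwards along the Liouville flow so that all closed Reeb orbits of period at most $b$ are nondegenerate and of positive degree \cite{L1}.
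\item[(S2)] Attaching $1$-handles to a Liouville domain $A_-$ does not change $SH^*$ \cite{C}. Suppose that the orbits of $\partial A_-$ are nondegenerate and the attaching points are generic. Thinner and thinner handles give a decreasing sequence of domains $A_i$ containing $A_-$. For given $b$ and large $i$, the orbits of $\partial A_i$ of period less than $b$ are those of $\partial A_-$, near which the two boundaries coincide, together with orbits inside the handles. The latter are nondegenerate and of positive degree, and those of any fixed degree have periods tending to $0$. See \cite{C} and \cite[Section 6]{L1}.
\end{itemize}

\subsection{Rabinowitz Floer cohomology.}\label{secRab}

Let $H$ be a V-shaped Hamiltonian on $\hat A$. It equals a large constant $C$ on $\{r\leq\frac12\}$, by which we mean everything inside the hypersurface $\{r=\frac12\}$. It falls steeply to a minimum close to $0$ at $r=1$, and then rises steeply and linearly. Give an orbit the action $\int\lambda-\int H\,dt$, which the differential decreases. For $H$ steep enough, the orbits with action in a given interval $(b,c)$ lie near $\partial A$, and their Floer cohomology $RH^*_{(b,c)}(A)$ does not depend on $H$. The following properties are proved in \cite{CFO,CO}, where the grading is $n-*$.

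\begin{itemize}
\item[(R1)] $RH^*_{(-\eta,\eta)}(A)=H^*(\partial A)$, and $RH^*_{(\eta,b)}(A)=SH^*_{(\eta,b)}(A)$ naturally in $b$.
\item[(R2)] For $b,c>0$ there is an exact sequence, natural in $b$ and $c$,
\[
SH^{2n-j}_{<c}(A)^\vee\to SH^j_{<b}(A)\xrightarrow{\ \iota\ }RH^j_{(-c,b)}(A)\to SH^{2n-1-j}_{<c}(A)^\vee .
\]
For $b=c=\eta$ the map $\iota$ is restriction to the boundary.
\item[(R3)] For $c>b>0$, counting pairs of pants with inputs for $H$ and output for $2H$ gives a product $RH_{(-c,b)}\otimes RH_{(-c,b)}\to RH_{(b-c,2b)}$. The map $\iota$ is multiplicative.
\end{itemize}

\section{Distinguishing the domains $W_N$.}

We first show that $X$ is empty. Next we show that invertible elements of $SH^*(B_N)$ have degrees divisible by $N$. In the other direction, we show that an invertible element of degree $2N$ exists for every suitable filling of the boundary of a sum of copies of $P_N$ and a flexible domain. Theorem \ref{main} follows by comparing these two statements.

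\subsection{The ball $X$ is empty.}

\begin{proof}[Proof of Theorem \ref{twin}]
In view of \eqref{sandwich} and Proposition \ref{balls}, it remains to show that $\cW(X)=0$. Let $C_K$, $C_1$ and $C_2$ be the cocores of $h_K$, $h_1$ and $h_2$ in $Z$.

By Lemma \ref{loosehandle}, $C_2$ corresponds to the cocore of the flexible summand of $B\bcs Q_0$. So $C_2=0$ in $\cW(Z)$, by (F3) and (F4). By (F2), restriction $\cW(Z)\to\cW(Z^-)$ is then an equivalence. In $Z^-=B\bcs(T\cup h_1)$ the disc $C_1$ lies in the second summand, which is a standard ball. So $C_1=0$ as well, and $C_K$ generates $\cW(Z)$.

By Lemmas \ref{carve}(3) and \ref{hook}, the disc $D$ meets the core of $h_K$ exactly once. Its other intersections with the skeleton are in the cores of $h_1$ and $h_2$. By (F1), $D$ is isomorphic to a shift of $C_K$. By (F2), $\cW(X)=\cW(Z)/D=0$.
\end{proof}

\subsection{Invertible elements for $B_N$.}

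\begin{lem}\label{lower}
If $SH^\delta(B_N)$ contains an invertible element, then $N$ divides $\delta$. In particular $SH^*(B_N)\neq0$.
\end{lem}

\begin{proof}
Let $U_0\prec B_N$ be a domain with completion $\hat M_0\times T^*S^1$, and let $\tilde U_0$ be its $d$-fold cover \eqref{cover}. The Milnor fiber $F$ contains an exact Lagrangian sphere $\Sigma$ with zero Maslov class for $\Omega_F$. For $m\geq3$, take a vanishing cycle. For $m=2$, $F$ is a punctured elliptic curve and $\Omega_F$ is translation invariant, so take a closed flat geodesic and isotope it to be exact. Thus the completion of $\tilde U_0$ contains the exact Lagrangian $L=\Sigma\times S^1\times S^1$. By \eqref{volume} and the description of the trivialization on $U$, its Maslov class takes values in $2N\ZZ$.

Grade $SH^*(U_0)$ additionally by the classes of orbits in the deck group $\ZZ/d$, and let $SH^*_0(U_0)$ be the subring of class zero. A cylinder or pair of pants whose ends have class zero has exactly $d$ lifts. So, for pulled back Floer data, sending an orbit to the sum of its lifts gives a graded unital ring homomorphism $SH^*_0(U_0)\to SH^*(\tilde U_0)$. Consider the composition
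\[
\rho\colon SH^*_0(U_0)\to SH^*(\tilde U_0)\to SH^*(T^*L)\to H_0(\Omega L)=(\ZZ/2)[\pi_1L].
\]
For the last map, identify $SH^*(T^*L)$ with the loop homology ring \cite{AbS}, intersect with the based loop space, and project to $H_0$. Then $\rho$ is a unital ring homomorphism to a Laurent polynomial ring. The induced grading on $SH^*(T^*L)$ differs from the standard one by the Maslov class. Hence $\rho$ vanishes in degrees outside $2N\ZZ$.

Restricting the given element, we get $u\in SH^\delta(U_0)$ and $v\in SH^{-\delta}(U_0)$ with $uv=1$. Decomposing by $\ZZ/d$ gives $\sum_a u_av_{-a}=1$, so $\rho(u_av_{-a})\neq0$ for some $a$. The powers $u_a^d$ and $v_{-a}^d$ lie in $SH^*_0(U_0)$, and
\[
\rho(u_a^d)\,\rho(v_{-a}^d)=\rho(u_av_{-a})^d\neq0 .
\]
So $2N$ divides $d\delta$. As $N$ is a prime larger than $d$, it divides $\delta$. The last claim follows because the zero ring has an invertible element in every degree.
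\end{proof}

\begin{rem}
This already gives one empty exotic $\RR^{2n}$. If $X_N$ embedded in $\CC^n$, Lemma \ref{replace} would give a filling $A'$ of the standard sphere with $B_N\prec A'$, and hence with $SH^*(A')\neq0$. That contradicts a theorem of Seidel and Smith \cite[Corollary 6.5]{Se3}.
\end{rem}

\subsection{An invertible element of small action.}

\begin{prop}\label{model}
Let $Q$ be a simply connected flexible domain with $c_1=0$. The boundary connected sum of $Q$ with finitely many copies of $P_N$ is deformation equivalent to a Liouville domain $A$ with the following properties, for a generic $\ell\in(1,2)$.
\begin{itemize}
\item[(a)] There are $x_\pm\in SH^{\pm2N}_{<\ell}(A)$ with $x_+x_-=1$ in $SH^0_{<2\ell}(A)$.
\item[(b)] Every closed Reeb orbit of period at most $50$ is nondegenerate. Either it and its underlying simple orbit both have positive degree, or both have degree at most $-4$.
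\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: (b) holds for $(P_N,\lambda_R)$ when $R$ is large.} The Hamiltonian field of $\Phi$ is $2p\,\partial_\theta+\xi$, where $\partial_\theta$ generates the circle action. Here $\xi$ is the horizontal lift of the Hamiltonian field of $\phi$ for the form $R\,d\lambda_M+p\sigma$. The function $p$ is conserved, and $\xi$ has $C^1$-norm $O(1/R)$. The value of $\lambda_R$ on $2p\,\partial_\theta+\xi$ is the derivative of $\Phi$ along the Liouville field. On $\partial P_N$ this has a positive lower bound independent of $R$. So Reeb orbits of period at most $50$ are Hamiltonian orbits of uniformly bounded period.

A $C^1$-small vector field has no nonconstant closed orbits of bounded period. Hence for large $R$ our orbits are multiples of the fibers over critical points of $\phi$. In an invariant trivialization the linearized flow along such an orbit is generated by a small nondegenerate quadratic form. So the orbit is nondegenerate, with index at most $n-1$ in absolute value in that trivialization. Passing to the global trivialization gives
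\[
|\gamma|\in2Nj+[-2,\,2n-4],
\]
where $j\neq0$ is the winding number of $\gamma$ around the suitably oriented fiber. Since $N>n$, this proves (b).

\emph{Step 2: (a) holds for $(P_N,\lambda_R)$.} The circle action preserves $\lambda_R$ and extends to $\hat P_N$, with Hamiltonian $\hat p=\lambda_R(\partial_\theta)$. On the end, $\hat p$ is homogeneous of degree one, Poisson commutes with $r$, and satisfies $|\hat p|\leq r$. Floer cohomology, continuation maps and products are defined for Hamiltonians of the form $ar+b\hat p$ at infinity. Indeed, the no-escape argument of \cite[Lemma 7.2]{AS1} needs only monotonicity and the identities $\lambda(X_H)=H$ and $dr(X_H)=0$; see also \cite{R}.

Following \cite{Se1}, compose loops with the circle action or its inverse. This identifies the Floer complex for $\eta r$ with those for $\eta r+\hat p$ and $\eta r-\hat p$, shifting degrees by $2N$ in opposite directions. Let $y_\pm$ be the images of the unit, labeled so that $y_\pm$ has degree $\pm2N$. Rotate maps from the pair of pants by a circle-valued function on the domain, with winding numbers $1$ and $-1$ at the inputs and $0$ at the output. This identifies $y_+y_-$ with $1\cdot1=1\in SH^0_{<2\eta}(P_N)$. Since $\eta r\pm\hat p\leq\ell r$, continuation takes $y_\pm$ to classes $x_\pm$ satisfying (a).

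\emph{Step 3: the connected sum.} Since $SH^*(Q)=0$, we can scale $Q$ down until its unit vanishes in $SH^*_{<\ell}(Q)$. Then (a) holds for $Q$ with $x_\pm=0$. Property (a) passes to subdomains, so by (S1) we can arrange (b) as well. Let $A_-$ be the disjoint union of $Q$ and the copies of $P_N$. Perturb its boundary slightly inwards to make all orbits nondegenerate. Then $A_-$ satisfies (a) and (b).

Join the components by $1$-handles, and let $A_i$ be the domains of (S2). They satisfy (b) for large $i$. We claim that for $b=\ell$ and $b=2\ell$, restriction gives an isomorphism
\begin{equation}\label{limit}
\varinjlim_i SH^*_{<b}(A_i)\cong SH^*_{<b}(A_-).
\end{equation}
Fix $c>b$ and a finite range of degrees. For large $i$ the handle orbits in that range have period less than $b$. So the complexes computing $SH^*_{(b,c)}(A_i)$ and $SH^*_{(b,c)}(A_-)$ have the same generators in that range. Restriction is a monotone continuation map, between Hamiltonians which we may take to agree near those generators. The only continuation solutions which preserve the action are the constant ones, and these are regular. So the chain map is triangular, with ones on the diagonal. Letting first $i$ and then $c$ tend to infinity gives
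\[
\varinjlim_i SH^*_{(b,\infty)}(A_i)\cong SH^*_{(b,\infty)}(A_-).
\]
Also $SH^*(A_i)\cong SH^*(A_-)$ by (S2). The five lemma now proves \eqref{limit}.

By \eqref{limit} the classes $x_\pm$ lift to some $A_i$. After $i$ is increased, the lifts satisfy $x_+x_-=1$. Take $A=A_i$.
\end{proof}

\subsection{Changing the filling.}

Let $A$ be as in Proposition \ref{model}. Let $A'$ be a simply connected Liouville domain with $c_1=0$ whose boundary is contactomorphic to $Y=\partial A$. By moving $\partial A'$ inside $\hat A'$ we may assume that the contact forms agree. Since $Y$ is simply connected, the degrees of Reeb orbits are the same for both fillings.

\begin{lem}\label{stretch}
The following groups and maps are the same for $A$ and for $A'$:
\begin{gather}
RH_{(\eta,2\ell)}\to RH_{(\eta,4\ell)},\label{d1}\\
RH_{(-4\ell,\ell)}\to RH_{(-2\ell,\ell)},\qquad
RH_{(-2\ell,\ell)}^{\otimes2}\to RH_{(-\eta,2\ell)}\leftarrow RH_{(-\eta,\eta)}.\label{d2}
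\end{gather}
\end{lem}

\begin{proof}
Use the same V-shaped Hamiltonian $H$ on both sides, with $C>20$, and compute the last two groups with $2H$. The generators then agree. The differentials and the product count rigid Floer cylinders and pairs of pants of energy at most $5\ell<10$.

Choose almost complex structures which agree on $\{r\geq\frac14\}$. Take them generic and domain-dependent near $r=1$. On $\{r\leq\frac12\}$ take them generic among domain-independent structures which are cylindrical on the neck $\{\frac14\leq r\leq\frac12\}$. It suffices to show that once the neck is stretched far enough, no rigid solution in either filling reaches its middle. Suppose instead that a sequence of solutions does so as the length tends to infinity. They are holomorphic on $\{r\leq\frac12\}$, so a subsequence converges to a building \cite{BEHWZ,BO}.

First, no circle $\{s\}\times S^1$ in an end of the domain is mapped into $\{r<\frac12\}$. Suppose one is. Replace $\lambda$ by $\chi(r)\alpha$, where $\chi$ is nondecreasing, equals $r$ for $r\geq\frac12$, and vanishes for $r\leq\frac14$ and on the image of the circle. The resulting energy density is still nonnegative, and the total energy is unchanged. So the new action of the circle differs from that of the asymptotic orbit by less than $10$, and is greater than $-18$. But it equals $-C$ or $-2C$, a contradiction.

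Consequently the ends can break only along periodic orbits of bounded action, and these lie near $r=1$. By exactness there are no holomorphic components without positive punctures. So the top level is a possibly broken Floer cylinder or pair of pants, with a non-empty collection of extra negative punctures. Each of these is asymptotic to a Reeb orbit $\gamma_i$, and is capped by a holomorphic building of genus zero. Every component of a cap has exactly one positive puncture. The cap on $\gamma_i$ accounts for energy at least a quarter of the period of $\gamma_i$. So all Reeb orbits which occur have period less than $40$, and (b) applies to them.

Next, $|\gamma_i|>0$ for all $i$. Consider a component of a cap whose positive orbit has negative degree. It covers a somewhere injective curve, with positive orbit $\gamma'$ and negative orbits $\gamma'_j$. By (b), $|\gamma'|<0$. By genericity the index $|\gamma'|-\sum_j|\gamma'_j|$ of that curve is nonnegative, so some $\gamma'_j$ has negative degree. By (b) again, the original component has a negative orbit of negative degree. The same reasoning then applies to the component below that orbit. Since a cap has finitely many components, this process cannot start.

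Finally, the Floer components of the top level are regular. The sum of their indices is the index of the original solutions minus $\sum_i|\gamma_i|$. For the product this sum is negative. For the differential it is at most $0$, while a nontrivial cylinder has index at least $1$. Both cases are impossible.
\end{proof}

\begin{prop}\label{upper}
The group $SH^{2N}(A')$ contains an invertible element.
\end{prop}

\begin{proof}
By (b), no orbit of period less than $3\ell$ has degree $-2$ or $-3$. Also $H^{2n-1}(A)=0$. Hence $SH^{2n-1}_{<3\ell}(A)=0$. If $y\in SH^{2n-1\mp2N}_{<2\ell}(A)$, then $x_\pm y=0$. So the image of $y$ in $SH_{<4\ell}(A)$, which equals $x_\mp x_\pm y$, is zero.

The degrees $2n-1\mp2N$ lie outside $[-1,2n]$. In these degrees $SH_{<b}=RH_{(\eta,b)}$ for both fillings, by (R1). Applying Lemma \ref{stretch} to \eqref{d1}, we conclude that
\begin{equation}\label{zero}
SH^{2n-1\mp2N}_{<2\ell}(A')\to SH^{2n-1\mp2N}_{<4\ell}(A')\quad\text{is zero.}
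\end{equation}

Let $s_\pm=\iota(x_\pm)\in RH^{\pm2N}_{(-4\ell,\ell)}(A)$, and regard these as classes for $A'$ by Lemma \ref{stretch}. By (R2), the obstruction to lifting their images in $RH_{(-2\ell,\ell)}(A')$ to $SH_{<\ell}(A')$ lies in the image of the dual of \eqref{zero}. So there are lifts $x'_\pm\in SH^{\pm2N}_{<\ell}(A')$.

For either filling, $\iota(1)\in RH^0_{(-\eta,2\ell)}$ is the image of the generator of $RH^0_{(-\eta,\eta)}=H^0(Y)=\ZZ/2$. So (R3), property (a) and \eqref{d2} give $\iota(x'_+x'_-)=\iota(1)$ in $RH^0_{(-\eta,2\ell)}(A')$. By (R2), the kernel of this map $\iota$ is a quotient of $H^{2n}(A')^\vee=0$. Therefore $x'_+x'_-=1$.
\end{proof}

\subsection{Proof of the main theorem.}

\begin{proof}[Proof of Theorem \ref{main}]
We have already checked the first property. The second follows from Theorem \ref{twin}, (F3) and (F4). The last two follow from the next claim, since $X_{N'}\subset W_{N'}$ and $Q\subset Q\bcs X_N$.

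\smallskip
\noindent\emph{Claim. Let $N\neq N'$ be in $\cN$, and let $Q$ be a connected flexible domain with $c_1|_{\pi_2}=0$. Then $X_{N'}$ has no symplectic embedding into the completion of $Q\bcs X_N$.}
\smallskip

Suppose there is one, and lift it to the universal cover, where $c_1=0$. The backward Liouville flow of its compact image meets only finitely many lifted handles. So the image lies in the completion of a finite connected sub-handlebody of the cover. Enlarge this so that it contains each copy of $X_N$ which it meets, and a lifted loose chart for each of its $n$-handles coming from $Q$. It then has the form $Q'\bcs X_N^{\natural k}$, where $Q'$ is flexible with $c_1=0$, and we may assume $k\geq1$. Attach subcritical $2$-handles to $Q'$ to make it simply connected, framed so that $c_1$ stays zero.

By \eqref{sandwich} and the inclusion $B_N\subset P_N$,
\[
Q'\bcs(X_N')^{\natural k}\ \subset\ A:=\bigl(Q'\bcs Q_0^{\natural k}\bigr)\bcs P_N^{\natural k}.
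\]
Up to deformation, $A$ is a domain as in Proposition \ref{model}. Replace each of the $k$ copies of $X_N'$ in $A$ by $X_N$. This gives a simply connected filling $A''$ of $\partial A$ with $c_1=0$ which contains $Q'\bcs X_N^{\natural k}$. Hence $X_{N'}\prec A''$.

By Lemma \ref{replace}, there is a simply connected filling $A'$ of $\partial A$ with $c_1=0$ such that $B_{N'}\subset X'_{N'}\prec A'$. By Proposition \ref{upper}, $SH^{2N}(A')$ contains an invertible element, and by restriction so does $SH^{2N}(B_{N'})$. Lemma \ref{lower} now says that $N'$ divides $2N$. This is impossible for distinct odd primes.
\end{proof}

\section{Extensions and further research.}

The contact spheres $\partial X_N$ are also pairwise distinct. If $\partial X_N$ and $\partial X_{N'}$ were contactomorphic, we could replace $X_N'\subset Q_0\bcs P_N$ by $X'_{N'}$ and reach the same contradiction as above. So for every $n\geq3$ there are infinitely many contact structures on $S^{2n-1}$, each filled both by an empty ball and by a ball which is not empty.

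We do not know whether Theorem \ref{main} holds when $c_1(W)$ is non-zero on $\pi_2(W)$. The domains $W_N$ are still defined and empty in that case. However, both Lemma \ref{stretch} and the invariant itself use the integer grading, so a proof would need another way of comparing the fillings of a contact manifold.

\end{document}
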